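\documentclass{llncs}
\usepackage{times}
\usepackage{amsmath,amssymb,enumitem}

\spnewtheorem{observation}{Observation}{\bfseries}{\itshape}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bigoh}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rd}[2]{\lfloor #1\rfloor_{#2}}
\newcommand{\type}{\mathit{type}}
\newcommand{\val}{\mathit{val}}
\newcommand{\rew}{\mathit{rew}}
\newcommand{\Val}{\operatorname{Val}}
\newcommand{\Eval}{\textsc{Eval}}
\newcommand{\Sweep}{\textsc{Sweep}}

\begin{document}

\title{Solving Parity and Stochastic Games on Graphs of Small Directed Treewidth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
\noindent Parity games can be solved in polynomial time on graphs of any fixed treewidth, but the degree of the polynomial grows with the width. Can this dependence be removed? Does tractability extend to directed treewidth? And what about mean-payoff and stochastic games, for which polynomial time has been open even at constant treewidth?

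We answer these questions with one deterministic algorithm. For every fixed $\eps>0$, it solves parity, mean-payoff, discounted and simple stochastic games of encoding length $L$ and directed treewidth $k$ in time $2^{\bigoh(k^{1+\eps})}\cdot L^{\bigoh(1)}$. The algorithm picks a small modulator and describes the rest of the game by a few representative types, which it refines as it goes. We also show that parity games are fixed-parameter tractable when parameterized by the rank-width of the digraph, and more generally when a large but well-structured modulator to small directed treewidth is given.
\end{abstract}

\section{Introduction}

Parity games, mean-payoff games and simple stochastic games are basic models in verification and synthesis. Each reduces to the next, and their decision problems lie in $\mathrm{NP}\cap\mathrm{coNP}$~\cite{Condon92,Jurdzinski98,ZwickPaterson96}. Parity games can be solved in quasi-polynomial time~\cite{CaludeJKLS17}, but we know of no polynomial algorithm for any of the three. Much work has therefore gone into exploiting the structure of the \emph{arena}, the digraph on which the game is played. For a structural parameter $k$ and input length $L$, the aim is a running time of $f(k)\cdot L^{\bigoh(1)}$, in which case the problem is \emph{fixed-parameter tractable} (FPT).

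Two methods have been used for this purpose.

\begin{enumerate}[leftmargin=*]
\item[A.] \emph{Dynamic programming.} Obdr\v{z}\'alek solved parity games in polynomial time for every fixed treewidth~\cite{Obdrzalek03} and every fixed clique-width~\cite{Obdrzalek07}. The same is known for DAG-width~\cite{BerwangerDHKO12} and Kelly-width~\cite{HunterKreutzer08}. These algorithms list the ways in which a part of the game can behave at its boundary. With $d$ priorities, even the improved treewidth algorithm of Fearnley and Schewe~\cite{FearnleySchewe13} pays a factor $d^{\Theta(k)}$, and $d$ may be as large as the number of vertices. Further parameters are studied in~\cite{GajarskyLMMO15}.
\item[B.] \emph{Nested search.} In games with numerical values, a boundary can behave in exponentially many ways. One can instead search for the values on a separator and solve the remainder recursively. This is polynomial for simple stochastic games with a feedback vertex set of fixed size~\cite{AugerCS14}. For $n$-vertex turn-based stochastic games of constant treewidth, Chatterjee, Meggendorfer, Saona and Svoboda~\cite{ChatterjeeMSS23} obtained the bound $n^{\bigoh(\log n)}$.
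\end{enumerate}

To our knowledge, three questions have remained open. Are parity games FPT parameterized by treewidth or clique-width? Are they polynomial for fixed directed treewidth? Are mean-payoff games or simple stochastic games polynomial for fixed treewidth?

We answer all three positively. Our approach loosely resembles an idea of Eiben, Ganian and Szeider~\cite{EibenGS15}, developed for model checking on graphs of high rank-width. They exchange each large part with a simple interface for a small representative of its \emph{type}, and then apply an algorithm for small modulators. Their types come from a fixed finite set. In a game, the behavior of a part involves arbitrarily large numbers, so we use approximate types and let the algorithm discover which distinctions matter. Our results are as follows.\smallskip

\begin{enumerate}[leftmargin=*,nosep]
\item We show that the part of a game outside a small modulator can be represented by few types, and that these can be found efficiently.
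\end{enumerate}
\smallskip
A type records differences of values, rounded to a finite set $\Gamma$ of thresholds. For a modulator of size $m$, the procedure of Section~\ref{sec:finding} examines only $(m+\log|\Gamma|)^{\bigoh(1)}$ types. Its innermost step is the balanced-point method of Chen, Li and Yannakakis~\cite{ChenLY24}, which finds approximate fixed points of $\ell_\infty$-contractions with few queries. We run that method on a small and growing subset of $\Gamma$ to control its running time. As in Clarkson's linear programming algorithm~\cite{Clarkson95}, every unsuccessful round makes progress on one of a few unknown objects.
\smallskip

\begin{enumerate}[leftmargin=*,nosep]
\item[2.] We give an FPT algorithm for systems of monotone, translation-invariant inequalities whose dependency digraph has small separators.
\end{enumerate}
\smallskip
The systems are defined in Section~\ref{sec:systems} and solved in Section~\ref{sec:solving}. Nesting fixed-point computations is a known technique (see, e.g.,~\cite{FearnleyPS22}), but it multiplies the cost by the bit length of the values at every level. We show that polynomially many thresholds, shared by all levels, are enough. The cost per level then becomes polylogarithmic. It is paid for by cutting the arena into pieces that are smaller by a polylogarithmic factor.
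\smallskip

\begin{enumerate}[leftmargin=*,nosep]
\item[3.] We solve parity, mean-payoff, discounted and simple stochastic games of directed treewidth $k$ in time $2^{\bigoh(k^{1+\eps})}\cdot L^{\bigoh(1)}$.
\end{enumerate}
\smallskip
This is proved in Section~\ref{sec:games}. All numbers are given in binary, and the number of priorities is unrestricted. Directed treewidth is bounded by a function of each of treewidth, DAG-width and Kelly-width~\cite{BerwangerDHKO12,HunterKreutzer08,JohnsonRST01}, so the games are FPT for all these parameters. The result also covers turn-based stochastic mean-payoff games and the approximation of concurrent discounted games.
\smallskip

\begin{enumerate}[leftmargin=*,nosep]
\item[4.] We prove that parity games are FPT parameterized by rank-width, and hence by clique-width.
\end{enumerate}
\smallskip
In Section~\ref{sec:wsm} we obtain this from a more general statement about a directed version of the well-structured modulators of~\cite{EibenGS15}.

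\section{Preliminaries}\label{sec:prel}

Logarithms are binary. Inequalities and maxima of vectors are taken coordinatewise, and $x+c$ is the vector obtained by adding the number $c$ to every entry of $x$. We fix a rational $0<\eps\le1$. Constants hidden in $\bigoh$-notation may depend on $\eps$.

\paragraph{Directed Treewidth.}
For a digraph $D=(V,E)$ and $C\subseteq V$, we write $D[C]$ for the subdigraph induced by $C$, and $D-C$ for $D[V\setminus C]$. Loops are allowed.

An \emph{arboreal decomposition}~\cite{JohnsonRST01} of $D$ consists of a rooted tree, a partition $(B_t)$ of $V$ indexed by its nodes, and a set $Y_e\subseteq V$ for every tree edge $e$. Let $V_t$ be the union of the sets $B_{t'}$ over the subtree rooted at $t$. If $e$ joins $t$ to its parent, then $V_t$ must be disjoint from $Y_e$, and no walk in $D-Y_e$ may leave $V_t$ and return to it. The \emph{width} is the maximum of $|B_t\cup\bigcup_{e\ni t}Y_e|-1$ over all $t$. The \emph{directed treewidth} of $D$ is the least width of such a decomposition. It is at most the treewidth of the underlying undirected graph.

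\begin{theorem}[\cite{CamposLMS22}]\label{thm:dtw}
Given an $n$-vertex digraph of directed treewidth at most $k$, where $k\ge2$, an arboreal decomposition of width $\bigoh(k)$ can be computed in time $2^{\bigoh(k\log k)}\cdot n^{\bigoh(1)}$.
\end{theorem}

\paragraph{Rank-width.}
Let $A$ be the adjacency matrix of $D$ over $\mathrm{GF}(2)$. The \emph{cut-rank} of $X\subseteq V$ is the sum of the ranks of $A[X,V\setminus X]$ and $A[V\setminus X,X]$. A \emph{rank-decomposition} is a rooted binary tree with leaf set $V$. Its width is the largest cut-rank of the set of leaves below a node, and the \emph{rank-width} of $D$ is the least possible width. This is the bi-rank-width of Kant\'e and Rao. It is bounded on a class of digraphs exactly when clique-width is~\cite{KanteRao13}.

\begin{theorem}[\cite{KanteRao13}]\label{thm:rw}
Given a digraph of rank-width at most $k$, a rank-decomposition of width at most $k$ can be computed in \emph{FPT} time parameterized by $k$.
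\end{theorem}

\paragraph{Games.}
A \emph{stochastic game} has a finite set $V$ of vertices. At a vertex $v$, the players Max and Min choose actions $i$ and $j$ from finite nonempty sets. Max receives a reward $\rew(v,i,j)$, and the play moves to $u$ with probability $P(u\mid v,i,j)$. All data are rational, and after an affine rescaling the rewards lie in $[0,1]$. The \emph{arena} has an arc $vu$ whenever some $P(u\mid v,i,j)$ is positive. The game is \emph{turn-based} if at each vertex one of the players has only one action. In general it is called \emph{concurrent}. A \emph{positional} strategy fixes one action per vertex.

Let $a_0,a_1,\dots$ be the rewards of a play. In a \emph{discounted game} with factor $\lambda\in(0,1)$ the payoff is $(1-\lambda)\sum_t\lambda^ta_t$. In a \emph{mean-payoff game} it is the lower limit of the averages of the rewards. The \emph{value} $\val(v)$ is the expected payoff under optimal play from $v$. A \emph{simple stochastic game} asks for the probability of reaching a target. It is the turn-based mean-payoff game in which the target is absorbing with reward $1$ and all other rewards are $0$.

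We write $\Val$ for the value of a zero-sum matrix game. It can be computed by linear programming, it is monotone in the entries, and it commutes with adding a constant and with positive scaling.

\begin{theorem}[\cite{Shapley53}]\label{thm:shapley}
The values of a discounted game are the unique solution of
\[
\val(v)=\Val\Big[(1-\lambda)\,\rew(v,i,j)+\lambda\sum_uP(u\mid v,i,j)\,\val(u)\Big]_{i,j}\qquad(v\in V).
\]
In a turn-based game, actions attaining these values form optimal positional strategies.
\end{theorem}

\begin{theorem}[\cite{AnderssonMiltersen09}]\label{thm:am}
Given a turn-based stochastic game, one can compute in polynomial time a rational $\lambda\in(0,1)$ such that all positional strategies that are optimal for discount factor $\lambda$ are optimal for mean payoff.
\end{theorem}

In a \emph{parity game}, each vertex has an owner, a non-negative integer \emph{priority} $\pi(v)$ and at least one outgoing arc. The owner chooses the next arc. Max wins if the largest priority seen infinitely often is even. With $n\ge2$ vertices we may assume $\pi(v)\le2n$. Max then wins from $v$ exactly when $v$ has positive value in the mean-payoff game on the same arena with rewards $(-n)^{\pi(\cdot)}$, taken before rescaling~\cite{Jurdzinski98}.

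\section{Monotone Systems and Their Modulators}\label{sec:systems}

We work with integer inequalities that keep only two properties of the equations in Theorem~\ref{thm:shapley}. An extra variable $g\notin V$, the \emph{ground}, serves as the origin.

\begin{definition}\label{def:system}
A \emph{monotone system} on a digraph $D=(V,E)$ assigns to each $v\in V$ a function $F_v:\ZZ^{V\cup\{g\}}\to\ZZ$, depending only on the entries at $g$ and at the out-neighbors of $v$, such that
\begin{enumerate}
\item $x\le x'$ implies $F_v(x)\le F_v(x')$, and
\item $F_v(x+c)=F_v(x)+c$ for all $c\in\ZZ$.
\end{enumerate}
We also require $F_v(0)\ge0$. A vector $x$ \emph{satisfies} $v$ if $x_v\le F_v(x)$. It is a \emph{solution} if $x_g=0$ and it satisfies all $v\in V$. For a positive integer $W$, the system is \emph{$W$-bounded} if no solution has an entry above $W$.
\end{definition}

We apply $F_v$ to any integer vector that is defined on the entries it depends on. The following consequence of the definition will be used repeatedly.

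\begin{observation}\label{obs:raise}
If $x$ satisfies $v$, then so does $x+c$ for every $c\in\ZZ$, and so does every $x'\ge x$ with $x'_v=x_v$.
\end{observation}

In particular, if two vectors satisfy $v$, then so does their maximum. The zero vector is a solution. Hence a $W$-bounded system has a \emph{greatest solution} $x^*$, and $0\le x^*\le W$.

The algorithm accesses the structure of $D$ only through separators.

\begin{definition}
A \emph{separator routine of order $k\ge1$} for $D$ takes a set $K\subseteq V$ and returns a set $Y\subseteq K$ with $|Y|\le k$ such that every strong component of $D[K\setminus Y]$ has at most $|K|/2$ vertices.
\end{definition}

The next two lemmas are standard. The second provides our modulators.

\begin{lemma}\label{lem:routine}
An arboreal decomposition of width $k-1$ yields a polynomial-time separator routine of order $k$.
\end{lemma}

\begin{proof}
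For $K\neq\emptyset$, choose a lowest node $t$ with $|V_t\cap K|>|K|/2$, and let $Y=K\cap(B_t\cup\bigcup_{e\ni t}Y_e)$. A strong component of $D[K\setminus Y]$ avoids $B_t$ and all $Y_e$ with $e\ni t$. So it is disjoint from $V_t$, or it lies in $V_{t'}$ for a child $t'$ of $t$. In both cases it has at most $|K|/2$ vertices.\qed
\end{proof}

\begin{lemma}\label{lem:modulator}
Given a nonempty $C\subseteq V$ and an integer $r\ge2$, fewer than $4r$ calls to a separator routine of order $k$ produce a set $S\subseteq C$ with $|S|<4rk$ such that every strong component of $D[C\setminus S]$ has at most $|C|/r$ vertices.
\end{lemma}

\begin{proof}
Start with $S=\emptyset$. While $D[C\setminus S]$ has a strong component $K$ with $|K|>|C|/r$, add the separator of $K$ to $S$. Two processed components are either disjoint, or nested with sizes differing by a factor of at least two. Thus fewer than $2^{i+1}$ of them have a size in $(|C|/2^{i+1},|C|/2^i]$. Summing over all $i\ge0$ with $2^i<r$ gives fewer than $4r$ calls.\qed
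\end{proof}

\section{Finding Small Representatives}\label{sec:finding}

In this section we consider a single modulator $S$ and treat everything outside it as a black box. We need some terminology to state the result.

A \emph{grid} is a finite set $\Gamma\subseteq\ZZ$ containing $0$. For $d\ge\min\Gamma$, let $\rd{d}{\Gamma}$ be the largest element of $\Gamma$ that is at most $d$. Let $S$ be a nonempty set, let $S^+=S\cup\{o\}$ for a new element $o$, and let $m\ge|S^+|$. A \emph{point} is a vector $x\in\ZZ^{S^+}$ with $x_o=0$. It \emph{fits} $\Gamma$ if $x_u-x_v\ge\min\Gamma$ for all $u,v\in S^+$. In that case its \emph{type} at $v\in S$ is
\[
\type_\Gamma(x,v)=\big(\rd{x_u-x_v}{\Gamma}\big)_{u\in S^+}.
\]
A \emph{test} over $\Gamma$ is a pair $(v,y)$ with $v\in S$, $y\in\Gamma^{S^+}$ and $y_v=0$. The black box \emph{accepts} or \emph{rejects} each test. We make no assumption on its answers, not even consistency.

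\begin{definition}
Consider a sequence of tests and their answers.
\begin{enumerate}
\item A point $z$ is \emph{confirmed} if for every $v\in S$ some test $(v,y)$ with $y\le z-z_v$ was accepted.
\item A point $x$ that fits $\Gamma$ is \emph{$\Gamma$-refuted} if some test $(v,y)$ with $\type_\Gamma(x,v)\le y$ was rejected.
\item A set $Z$ of confirmed points is \emph{$\Gamma$-representative} if every point $x$ that fits $\Gamma$ is $\Gamma$-refuted or satisfies $x\le z$ for some $z\in Z$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:represent}
Let $\Gamma$ be a grid of $\ell$-bit integers, and let $p\ge\max\{256,m,\log|\Gamma|\}$ be an integer. A $\Gamma$-representative set can be computed with at most $p^8$ tests over $\Gamma$, in time $p^{\bigoh(m)}\cdot(|\Gamma|+\ell)^{\bigoh(1)}$.
\end{theorem}

We first need points that split a set of candidates evenly. For a finite set $X$ of points, a point $z$ and $v\in S^+$, let
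\[
X_v(z)=\{\,x\in X\mid x-x_v\le z-z_v\,\}.
\]
Equivalently, $x\in X_v(z)$ if the largest entry of $x-z$ is attained at $v$. The following lemma is a one-sided version of the balanced points of~\cite{ChenLY24}. The point we compute is a tropical median in the sense of Com\u{a}neci and Joswig~\cite{ComaneciJoswig24}.

\begin{lemma}\label{lem:balanced}
Given a nonempty finite set $X$ of points, one can compute in polynomial time a point $z$ with $|X_v(z)|\ge|X|/m$ for all $v\in S^+$.
\end{lemma}

\begin{proof}
Minimize $|S^+|\sum_{x\in X}t_x+|X|\sum_{u\in S^+}z_u$ subject to $t_x+z_u\ge x_u$ for all $x\in X$ and $u\in S^+$. This linear program is feasible, and summing the constraints shows that it is bounded. It is the dual of a transportation problem, so an integral optimum can be found in polynomial time. Passing to $(t+z_o,z-z_o)$, we may assume $z_o=0$.

Fix $v\in S^+$. Decrease $z_v$ by one, and increase $t_x$ by one for every $x\in X_v(z)$. The result is feasible, since by integrality every other $x$ has $x_v-z_v\le t_x-1$. The objective changes by $|S^+|\cdot|X_v(z)|-|X|$, and by optimality this is non-negative.\qed
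\end{proof}

This suffices to handle small grids.

\begin{lemma}\label{lem:small}
Let $\Delta$ be a grid of $\ell$-bit integers. A $\Delta$-representative set can be computed with at most $2m^3\log(m|\Delta|)$ tests over $\Delta$, in time $(m|\Delta|)^{\bigoh(m)}\cdot\ell^{\bigoh(1)}$.
\end{lemma}

\begin{proof}
Call a point $x$ \emph{basic} if it fits $\Delta$ and there is a tree on $S^+$ with root $o$ such that $x_u-x_v\in\Delta$ whenever $u$ is the parent of $v$. The tree and these differences determine $x$. So there are at most $(m|\Delta|)^m$ basic points, and we can list them.

We claim that for every point $x$ that fits $\Delta$ there is a basic point $\hat x\ge x$ with $\type_\Delta(\hat x,v)\ge\type_\Delta(x,v)$ for all $v\in S$. Consider the points $x'\ge x$ with
\[
x'_u-x'_v\ge\rd{x_u-x_v}{\Delta}\qquad\text{for all }u,v\in S^+.
\]
They all fit $\Delta$, so there are finitely many, and $x$ is one of them. Let $\hat x$ be one with the largest sum of entries. Draw an arc from $v$ to $u$ whenever the inequality for $u,v$ is tight at $\hat x$. If some vertices had no path to $o$, we could increase all their entries by one without violating any inequality. Hence every vertex has a path to $o$, and $\hat x$ is basic. This proves the claim.

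The algorithm starts with the set $X$ of all basic points and with $Z=\emptyset$. While $X\ne\emptyset$, it computes $z$ by Lemma~\ref{lem:balanced}. Each $X_v(z)$ is nonempty, so $z$ fits $\Delta$. The algorithm makes the test $(v,\type_\Delta(z,v))$ for every $v\in S$.
\begin{itemize}
\item If the test for some $v$ is rejected, then all points of $X_v(z)$ are $\Delta$-refuted. We remove them from $X$.
\item Otherwise $z$ is confirmed. We add it to $Z$ and remove $X_o(z)$, which consists of the points $x\in X$ with $x\le z$.
\end{itemize}
Each round removes at least a $1/m$ fraction of $X$. So there are at most $1+m^2\ln(m|\Delta|)\le2m^2\log(m|\Delta|)$ rounds, each with at most $m$ tests. At the end, every basic point is $\Delta$-refuted or lies below a point of $Z$. By the claim, the same holds for every point that fits $\Delta$.\qed
\end{proof}

For a large grid $\Gamma$, we apply Lemma~\ref{lem:small} to subgrids $\Delta\subseteq\Gamma$ with $\min\Gamma\in\Delta$. The \emph{block} of $\gamma\in\Delta$ is the set $\{d\in\Gamma\mid\rd{d}{\Delta}=\gamma\}$. If this block has $\beta\ge2$ elements, then \emph{splitting at $\gamma$} adds its $(\lceil\beta/2\rceil+1)$-th smallest element to $\Delta$. If $\beta=1$, splitting does nothing. We say that $\gamma\in\Delta$ \emph{misses} $d\in\Gamma$ if
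\[
\rd{d}{\Delta}\le\gamma<d.
\]
In this case $\gamma=\rd{d}{\Delta}$ and $\beta\ge2$, and after splitting at $\gamma$ the block containing $d$ has at most $\lceil\beta/2\rceil$ elements. This gives the following bound.

\begin{observation}\label{obs:split}
Fix $d\in\Gamma$. In any sequence of splits, at most $\lceil\log|\Gamma|\rceil$ take place at a number that misses $d$.
\end{observation}

\begin{proof}[of Theorem~\ref{thm:represent}]
Start with $\Delta=\{\min\Gamma,0\}$ and perform $p^3+1$ phases. In each phase, run Lemma~\ref{lem:small} on $\Delta$, and then split once at every number that occurred as an entry of a test. Return the union $Z$ of the computed sets. All its points are confirmed.

Let $x$ fit $\Gamma$, and suppose that it lies below no point of $Z$. It fits $\Delta$, so each phase contains a rejected test $(v,y)$ with $\type_\Delta(x,v)\le y$. If $\type_\Gamma(x,v)\le y$, then $x$ is $\Gamma$-refuted. Otherwise there is $u$ such that $d=\rd{x_u-x_v}{\Gamma}$ exceeds $y_u$. Since $\rd{d}{\Delta}=\rd{x_u-x_v}{\Delta}\le y_u$, the entry $y_u$ misses $d$. There are at most $m^2$ such numbers $d$. By Observation~\ref{obs:split}, the second case occurs in at most $m^2\lceil\log|\Gamma|\rceil\le p^3$ phases. Hence $x$ is $\Gamma$-refuted.

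It remains to bound the cost. As long as $|\Delta|\le p^9$, a phase makes at most $20p^3\log p\le p^4$ tests and adds at most $p^5$ numbers to $\Delta$. Since $2+(p^3+1)p^5\le p^9$, the bound on $|\Delta|$ holds throughout. So there are at most $(p^3+1)p^4\le p^8$ tests, and the running time follows from Lemma~\ref{lem:small}.\qed
\end{proof}

\section{Solving Monotone Systems}\label{sec:solving}

We now apply Theorem~\ref{thm:represent} recursively to obtain our main technical result.

\begin{theorem}\label{thm:systems}
Let a $W$-bounded monotone system on an $n$-vertex digraph be given, together with $W$ and a separator routine of order $k$. Its greatest solution can be computed in time $2^{\bigoh(k^{1+\eps})}\cdot(n+\log W)^{\bigoh(1)}$, using $(n+\log W)^{\bigoh(1)}$ calls to the routine and to the functions $F_v$. The functions are evaluated only on vectors with entries in $[-W,W]$.
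\end{theorem}

The algorithm consists of several \emph{runs}. During a run, we keep a fixed grid $\Gamma$ with $\{-W,0\}\subseteq\Gamma\subseteq\{-W,\dots,W\}$. The integer $r\ge2$, and the integer $p$ used in Theorem~\ref{thm:represent}, will be chosen at the end.

For $C\subseteq V$, let $\partial C$ consist of $g$ and all out-neighbors of $C$ outside $C$. A vector $b$ is a \emph{boundary} for $C$ if its domain contains $\partial C$ and is disjoint from $C$. The following two procedures take a set and a boundary for it with entries in $\Gamma$. They extend the boundary to the set, again with entries in $\Gamma$.

\medskip\noindent
\textbf{Procedure} $\Sweep(R,w)$. Order the strong components $C_1,\dots,C_j$ of $D[R]$ so that every arc between two of them leads to the earlier one. For $i=1,\dots,j$, extend $w$ to $C_i$ by calling $\Eval(C_i,w|_{\partial C_i})$. Return the extended vector.

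\medskip\noindent
\textbf{Procedure} $\Eval(C,b)$. Here $D[C]$ is strongly connected and $b$ has domain $\partial C$.
\begin{enumerate}[nosep]
\item Let $S$ be the set given by Lemma~\ref{lem:modulator} for $C$ and $r$. It is nonempty, and we use the same set in all calls with this $C$. Put $R=C\setminus S$ and
\[
\Gamma_b=\Gamma\cup\{\,\gamma-b_t\mid\gamma\in\Gamma,\ t\in\partial C\,\}.
\]
\item Compute a $\Gamma_b$-representative set $Z$ by Theorem~\ref{thm:represent}. To answer a test $(v,y)$, put
\[
w_u=\rd{y_u}{\Gamma}\quad(u\in S),\qquad w_t=\rd{y_o+b_t}{\Gamma}\quad(t\in\partial C).
\]
Reject if one of the numbers to be rounded is below $-W$. Otherwise accept exactly when $F_v(\Sweep(R,w))\ge0$.
\item Extend $b$ to a vector $w$ by setting $w_u=\rd{\max(\{-W\}\cup\{z_u\mid z\in Z\})}{\Gamma}$ for $u\in S$. Return $\Sweep(R,w)$.
\end{enumerate}
\medskip

A run is the call $\Sweep(V,w)$, where $w$ has the single entry $w_g=0$. The set $\partial C$ may be large. In Step~2 it is represented by the single coordinate $o$, and its size enters the number of tests only through $\log|\Gamma_b|$.

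We first show that a run never overestimates. An extension of a boundary to $C$ is \emph{feasible} if it satisfies all vertices of $C$. It is \emph{safe} if it lies below a feasible extension of the same boundary.

\begin{lemma}\label{lem:safe}
Both procedures return safe extensions. In particular, the output of every run is at most $x^*$.
\end{lemma}

\begin{proof}
We use induction over the calls. Let $x$ be returned by $\Sweep(R,w)$. For each $C_i$ there is a feasible extension $x^i$ of $x|_{\partial C_i}$ that is at least $x$ on $C_i$. Replace $x$ by $x^i$ on $C_i$, simultaneously for all $i$. The result is at least $x^i$ on $\partial C_i$, so it satisfies all vertices of $C_i$ by Observation~\ref{obs:raise}. Hence $x$ is safe.

Now consider $\Eval(C,b)$. Let $z\in Z$, and let $\bar z$ be the vector equal to $z$ on $S$ and to $b$ on $\partial C$. For each $v\in S$, some test $(v,y)$ with $y\le z-z_v$ was accepted. Its vector $w$ has $w\le\bar z-z_v$ and $w_v=0$. By induction, $\Sweep(R,w)$ lies below a feasible extension of $w$ to $R$. Since the test was accepted, this extension also satisfies $v$. Add $z_v$ to all its entries, and then raise the entries outside $R$ to $\bar z$. By Observation~\ref{obs:raise}, we obtain an extension of $\bar z$ that satisfies all vertices of $R\cup\{v\}$. The maximum of these extensions over $v\in S$ is a feasible extension of $b$ to $C$ that agrees with $z$ on $S$.

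Extending $b$ by the constant $-W$ is also feasible, because $b\ge-W$ and $F_v(0)\ge0$. Let $x'$ be the maximum of this extension and those just obtained for all $z\in Z$. Then $x'$ is feasible, and on $S$ it is at least the vector $w$ of Step~3. By induction, the returned vector lies below a feasible extension $x''$ of this $w$ to $R$. The vector $\max(x',x'')$ satisfies all vertices of $R$. It also satisfies those of $S$, where it agrees with $x'$. Hence the returned vector is safe.\qed
\end{proof}

Next we identify the only way in which a run can underestimate. For $a\in V\cup\{g\}$, let $x^{(a)}=x^*-x^*_a$. The entries of these vectors are the \emph{true differences}. There are at most $(n+1)^2$ of them, and they lie in $[-W,W]$. We regard $\Gamma$ as a subgrid of $\{-W,\dots,W\}$, and we call a run \emph{clean} if no entry of a boundary passed to $\Sweep$ misses a true difference. In a clean run, every such boundary $w$ and every $a$ satisfy
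\begin{equation}\label{eq:clean}
w\ge\rd{x^{(a)}}{\Gamma}\quad\Longrightarrow\quad w\ge x^{(a)}.
\end{equation}
Here and below, vectors are compared on their common domain.

\begin{lemma}\label{lem:complete}
Let $a\in V\cup\{g\}$. In a clean run, every call whose boundary is at least $x^{(a)}$ returns a vector that is at least $x^{(a)}$. In particular, the output of a clean run is at least $x^*$.
\end{lemma}

\begin{proof}
We use induction over the calls, for all $a$ simultaneously. For $\Sweep$, the statement follows by applying the induction hypothesis to $C_1,\dots,C_j$ in turn.

Consider $\Eval(C,b)$ with $b\ge x^{(a)}$. Let $\xi$ be the point with $\xi_u=x^{(a)}_u$ for $u\in S$. All differences between its entries, including $\xi_o=0$, are true differences. So $\xi$ fits $\Gamma_b$.

We show that $\xi$ is not $\Gamma_b$-refuted. Let $(v,y)$ be a test made in Step~2 such that $\type_{\Gamma_b}(\xi,v)\le y$. For $u\in S$ we have $x^{(v)}_u=\xi_u-\xi_v$, and hence
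\[
\rd{x^{(v)}_u}{\Gamma}\le\rd{\xi_u-\xi_v}{\Gamma_b}\le y_u.
\]
For $t\in\partial C$ we have $x^{(v)}_t=x^{(a)}_t-\xi_v\le b_t-\xi_v$. Thus $\rd{x^{(v)}_t}{\Gamma}-b_t$ is an element of $\Gamma_b$ that is at most $\xi_o-\xi_v$. It is therefore at most $y_o$, that is,
\[
\rd{x^{(v)}_t}{\Gamma}\le y_o+b_t.
\]
So no number rounded for this test is below $-W$, and its vector $w$ satisfies $w\ge\rd{x^{(v)}}{\Gamma}$. By~\eqref{eq:clean} we have $w\ge x^{(v)}$. The induction hypothesis, with $v$ in place of $a$, gives
\[
F_v(\Sweep(R,w))\ge F_v(x^{(v)})=F_v(x^*)-x^*_v\ge0.
\]
Hence the test is accepted.

Since $Z$ is $\Gamma_b$-representative, it follows that $\xi\le z$ for some $z\in Z$. The vector $w$ of Step~3 is then at least $\rd{x^{(a)}}{\Gamma}$, and by~\eqref{eq:clean} it is at least $x^{(a)}$. The induction hypothesis for the final call to $\Sweep$ completes the step. The last statement of the lemma is the case $a=g$.\qed
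\end{proof}

\begin{proof}[of Theorem~\ref{thm:systems}]
Let $\ell=\lceil\log(2W+1)\rceil$. Start with $\Gamma=\{-W,0\}$ and perform $(n+1)^2\ell+1$ runs. After each run, split $\Gamma$, as a subgrid of $\{-W,\dots,W\}$, once at every number that occurred in a boundary passed to $\Sweep$. Return the maximum of all outputs.

Every run that is not clean causes a split at a number that misses a true difference. By Observation~\ref{obs:split}, at least one run is clean. So the algorithm returns $x^*$, by Lemmas~\ref{lem:safe} and~\ref{lem:complete}.

We now choose the parameters. We may assume $k\le n$. For an integer $N\ge n+\ell$, put
\[
h=k+(\log N)^{1/(1+\eps)},\quad r=\lceil h^{\eps/2}\rceil,\quad m=4rk,\quad p=\max\{256,m,\lceil\log N\rceil^2\}.
\]
Then $r\ge2$ and $\log N\le h^2$. Hence $\log p=\bigoh(\log h)=\bigoh(\log r)$, and $p=N^{\bigoh(1)}$. We have $|S^+|\le m$ by Lemma~\ref{lem:modulator}, and $|\Gamma_b|\le(n+2)|\Gamma|$. So Theorem~\ref{thm:represent} applies with this $p$ throughout any run that starts with
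\begin{equation}\label{eq:size}
\log\big((n+2)|\Gamma|\big)\le p.
\end{equation}

Consider such a run. A call to $\Eval$ makes at most $q=p^8+1$ calls to $\Sweep$. Give the outermost calls to $\Eval$ depth $0$. The distinct sets $C$ that occur at depth $i$ are pairwise disjoint and have at most $n/r^i$ vertices, and each is the argument of at most $q^i$ calls. Thus $i\le\log_rn$, and the total number of calls is
\[
\bigoh\big(n\cdot q^{1+\log_rn}\big)=\bigoh\big(q\cdot n^{1+\log q/\log r}\big)=N^{\bigoh(1)}.
\]
The run therefore adds $N^{\bigoh(1)}$ numbers to $\Gamma$. Consequently there is an integer $c$, depending only on $\eps$, with the following property: if~\eqref{eq:size} held for all earlier runs, then $(n+2)|\Gamma|\le N^c$ at the start of the current run. Choose $N=\max\{n+\ell,2^c\}$. Then $c\log N\le p$, and~\eqref{eq:size} holds for all runs by induction.

So there are $N^{\bigoh(1)}$ calls altogether, including those to the functions $F_v$ and to the separator routine. Apart from its subcalls, each call to a procedure takes time $p^{\bigoh(m)}\cdot N^{\bigoh(1)}$. Finally,
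\[
m\log p=\bigoh(h^{1+\eps/2}\log h)=\bigoh(h^{1+\eps})=\bigoh(k^{1+\eps}+\log N),
\]
which gives the stated running time.\qed
\end{proof}

\section{Applications to Games}\label{sec:games}

This section proves the following theorem. To \emph{solve} a parity game means to find the winner at every vertex. For other turn-based games it means to compute the exact values and optimal positional strategies.

\begin{theorem}\label{thm:games}
Consider games of encoding length $L$ whose arena has directed treewidth at most $k$.
\begin{enumerate}
\item Parity games, simple stochastic games, and turn-based stochastic games with discounted or mean payoff can be solved in time $2^{\bigoh(k^{1+\eps})}\cdot L^{\bigoh(1)}$.
\item The values of concurrent discounted games can be approximated within $2^{-\ell}$ in time $2^{\bigoh(k^{1+\eps})}\cdot(L+\ell)^{\bigoh(1)}$.
\end{enumerate}
\end{theorem}

We state the two steps in terms of separator routines, since Section~\ref{sec:wsm} needs that form.

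\begin{lemma}\label{lem:approx}
Given a polynomial-time separator routine of order $k$ for the arena, the values of a discounted game can be approximated within $2^{-\ell}$ in time $2^{\bigoh(k^{1+\eps})}\cdot(L+\ell)^{\bigoh(1)}$.
\end{lemma}

\begin{proof}
Let $c=1/(1-\lambda)$ and $W=\lceil2^\ell(c+1)\rceil$, so that $\log W=\bigoh(L+\ell)$. Define
\[
\Phi_v(x)=\Val\Big[(1-\lambda)\big(x_g+W\rew(v,i,j)\big)+\lambda\sum_uP(u\mid v,i,j)\,x_u\Big]_{i,j}
\]
and $F_v(x)=\lfloor\Phi_v(x)\rfloor$. These functions form a monotone system on the arena, and they can be evaluated in polynomial time. An integer vector $x$ satisfies $v$ exactly when $x_v\le\Phi_v(x)$.

Let $x$ be a solution, and put $\delta=\max_{v\in V}(x_v-W\val(v))$. By Theorem~\ref{thm:shapley}, $x_v\le\Phi_v(x)\le W\val(v)+\lambda\delta$ for every $v$. Hence $\delta\le\lambda\delta$, and so $\delta\le0$. In particular, the system is $W$-bounded.

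Conversely, let $x_g=0$ and $x_v=\lfloor W\val(v)-c\rfloor$. Since $\lambda(c+1)\le c$, we have
\[
\Phi_v(x)\ge W\val(v)-\lambda(c+1)\ge W\val(v)-c\ge x_v,
\]
so $x$ is a solution. It follows that $W\val(v)-c-1\le x^*_v\le W\val(v)$. We compute $x^*$ by Theorem~\ref{thm:systems} and return $x^*/W$.\qed
\end{proof}

\begin{lemma}\label{lem:exact}
Given a polynomial-time separator routine of order $k$ for the arena, each game in the first part of Theorem~\ref{thm:games} can be solved in time $2^{\bigoh(k^{1+\eps})}\cdot L^{\bigoh(1)}$.
\end{lemma}

\begin{proof}
Consider a turn-based discounted game. Fixing optimal actions turns the equations of Theorem~\ref{thm:shapley} into a nonsingular linear system. By Cramer's rule, the values have denominators at most $2^{\ell_0}$, where $\ell_0$ is a fixed polynomial in $L$. We apply Lemma~\ref{lem:approx} with $\ell=2\ell_0+2$ and recover the exact values by continued fractions. Theorem~\ref{thm:shapley} then gives optimal strategies.

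For mean payoff, we first choose $\lambda$ by Theorem~\ref{thm:am} and solve the discounted game. The resulting strategies are optimal. They define a Markov chain whose mean payoffs are the values, and these can be computed in polynomial time. Simple stochastic games and parity games reduce to this case as described in Section~\ref{sec:prel}. None of these steps changes the arena.\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:games}]
We may assume $k\ge2$. Theorem~\ref{thm:dtw} and Lemma~\ref{lem:routine} provide a polynomial-time separator routine of order $\bigoh(k)$, after preprocessing in time $2^{\bigoh(k\log k)}\cdot L^{\bigoh(1)}$. Now apply Lemmas~\ref{lem:approx} and~\ref{lem:exact}.\qed
\end{proof}

Choosing $\eps$ small enough gives polynomial time even for slowly growing width.

\begin{corollary}
For every fixed $\alpha<1$, the problems of Theorem~\ref{thm:games} can be solved in polynomial time on $n$-vertex arenas of directed treewidth $\bigoh((\log n)^{\alpha})$.
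\end{corollary}

\section{Parity Games with Well-Structured Modulators}\label{sec:wsm}

Complete digraphs have small rank-width and large directed treewidth, while acyclic digraphs have directed treewidth zero and may have large rank-width. Following~\cite{EibenGS15}, we combine the two parameters by allowing a modulator of any size, provided that it is simple both inside and at its interface.

\begin{definition}
A set $X$ of vertices of a digraph $D$ is a \emph{$k$-structured modulator} if the cut-rank of $X$, the rank-width of $D[X]$ and the directed treewidth of $D-X$ are all at most $k$.
\end{definition}

\begin{theorem}\label{thm:wsm}
Solving a parity game, given together with a $k$-structured modulator of its arena, is \emph{FPT} parameterized by $k$.
\end{theorem}

\begin{proof}
Let $D=(V,E)$ be the arena and $X$ the modulator. By Theorem~\ref{thm:games} we may assume $X\ne\emptyset$. We use the standard device of routing arcs through marker vertices along a decomposition.

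Compute a rank-decomposition of $D[X]$ by Theorem~\ref{thm:rw}, and let $X_t$ be the set of leaves below a node $t$. Partition $X_t$ into \emph{classes}: two vertices share a class if they have the same owner and the same in- and out-neighbors in $V\setminus X_t$. There are at most $2^k$ adjacency patterns towards each of $X\setminus X_t$ and $V\setminus X$. So there are at most $c=2^{2k+1}$ classes at $t$, and each is contained in a class at the parent of $t$.

For every node and every class $K$ at it, create three \emph{markers} of priority $0$. The marker $K^\uparrow$ has the same owner as $K$, and for each player $P$ the marker $K^\downarrow_P$ is owned by $P$. Delete all arcs of $D$ that have an end in $X$, except for loops, and add the following arcs.
\begin{enumerate}
\item At a leaf $v$, add $v\to\{v\}^\uparrow$, and add $\{v\}^\downarrow_P\to v$ for both $P$.
\item If a class $K$ is contained in the class $K'$ at the parent node, add $K^\uparrow\to (K')^\uparrow$, and add $(K')^\downarrow_P\to K^\downarrow_P$ for both $P$.
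\item If $K$ and $K'$ are classes at sibling nodes and $D$ has an arc from $K$ to $K'$, add $K^\uparrow\to (K')^\downarrow_P$, where $P$ owns $K$.
\item Let $K$ be a class at the root and $w\in V\setminus X$. If $D$ has an arc from $K$ to $w$, add $K^\uparrow\to w$. If $D$ has an arc from $w$ to $K$, add $w\to K^\downarrow_P$, where $P$ owns $w$.
\end{enumerate}
Finally, remove all markers that have no path to $V$. Call the result $D'$.

In items 3 and 4, the presence of one arc implies that all arcs between the two sets in that direction are present. Hence, for $v,w\in V$, there is a path from $v$ to $w$ through one or more markers and no other vertices exactly when $vw$ is a deleted arc. All markers on this path belong to the owner of $v$, and the markers alone contain no cycle. A move through markers is therefore a choice of a deleted arc by the owner of its tail. As markers have priority $0$, every vertex of $V$ has the same winner in both games.

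Let $Y$ be the set of the at most $3c$ markers at the root. Then $D'-Y$ is the disjoint union of $D-X$ and a digraph $H$. The underlying graph of $H$ has treewidth at most $9c$: at each node, take a bag containing its markers, those of its children and, if it is a leaf, its vertex. Theorem~\ref{thm:dtw} and Lemma~\ref{lem:routine} give separator routines for $D-X$ and for $H$. To separate a vertex set of $D'$, we take its intersection with $Y$ together with the separators of its parts in $D-X$ and in $H$. This is a polynomial-time routine of order $2^{\bigoh(k)}$ for $D'$, and Lemma~\ref{lem:exact} completes the proof.\qed
\end{proof}

Taking $X=V$, we obtain a statement that needs no additional input.

\begin{corollary}\label{cor:rw}
Solving parity games is \emph{FPT} parameterized by the rank-width of the arena, and also when parameterized by its clique-width.
\end{corollary}

\section{Conclusion}

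We have shown that parity, mean-payoff, discounted and simple stochastic games are fixed-parameter tractable with respect to directed treewidth (Theorem~\ref{thm:games}), and that parity games are also fixed-parameter tractable with respect to rank-width (Corollary~\ref{cor:rw}). The underlying algorithm (Theorem~\ref{thm:systems}) uses the inequalities only through evaluations, so it applies to any bounded monotone system.

Corollary~\ref{cor:rw} cannot be extended to games with rewards on arcs unless all mean-payoff games can be solved in polynomial time. Energy games, which are equivalent to the decision version of mean-payoff games, are as hard on complete bipartite arenas as in general~\cite{ChatterjeeHKN14}.

Two quantitative questions remain. The degree of our polynomial is independent of $k$, but it is large and grows as $\eps$ decreases, and it would be interesting to make it small. Also, the exponential dependence on $k$ in Theorem~\ref{thm:systems} comes from listing the basic points in Lemma~\ref{lem:small}. We do not know whether it can be made subexponential.

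\end{document}
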